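\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tr}{\mathrm{Tr}}
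\newcommand{\ch}{\mathrm{ch}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix} #1 & #2 \\ #3 & #4 \end{smallmatrix}\right)}

\title{The $p$-adic distribution of the Hecke eigenvalues $a_p$ in large weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Fix a prime $p \geq 5$ and a level $N$ prime to $p$. We prove an equidistribution theorem for the eigenvalues $a_p$ of $T_p$ on $S_k(\Gamma_0(N))$, regarded as $p$-adic numbers, as $k$ tends to infinity and converges in weight space. It covers the unit part of $a_p$ as well as the slope. The two become independent, and the unit part follows a law which is invariant under $\Zp^*$. For a thin set of weights we obtain this only up to roots of unity of $2$-power order. The proof shows that most eigenvalues are explicit ratios of factorials times $p$-adically almost periodic quantities.
\end{abstract}

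\section{Introduction}

Fix a prime $p \geq 5$ and an integer $N \geq 1$ prime to $p$. This paper is about the distribution of the eigenvalues of $T_p$ on $S_k(\Gamma_0(N))$ as the even weight $k$ grows. Their distribution as real numbers was found by Serre \cite{Ser97} and Conrey-Duke-Farmer \cite{CDF97}. Gouv\^ea \cite{Gou01} began the study of the corresponding $p$-adic question, which is also discussed in \cite{BG16} and \cite[Section 1.1]{BBL26}. He wrote each eigenvalue as a power of $p$ times a unit, set the unit aside, and found a striking pattern in the exponents, or slopes. Much has been proved about the slopes since then, but we know of no earlier result on the limiting distribution of the units. Here we treat the slope and the unit together.

We use the following terms. Let $v$ be the valuation on $\Cp$ with $v(p) = 1$, and let
\[
  \bT = \Cp^*/p^{\bZ}.
\]
A number $a \in \Cp^*$ is determined by $v(a)$ and its class $\langle a \rangle \in \bT$. If $v(a)$ is an integer, then this class amounts to the unit $a/p^{v(a)}$. Write $[y]$ for the unit mass at a point $y$, and consider the measure
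\[
  \mu_k = \frac{1}{\dim S_k(\Gamma_0(N))} \sum_{a_p} \left[ \left( \frac{v(a_p)}{k}, \langle a_p \rangle \right) \right]
\]
on $\bR \times \bT$, where $a_p$ runs over the non-zero eigenvalues of $T_p$, with multiplicity. Let $\sigma$ be the uniform probability measure on $[0, \frac{1}{p+1}]$. Let $\cX = \varprojlim_n \bZ/(p-1)p^n\bZ$. Let $\Xi$ be the group of roots of unity of $2$-power order in $\Qp$, so that $\Xi = \{\pm 1\}$ if $p \equiv 3 \bmod 4$. Finally, if $k = \sum_{e \geq 0} k_e p^e$ in base $p$, let $\ch(k)$ be the number of $e$ with $k_e \neq k_{e+1}$.

\begin{theorem}\label{main}
For every even $\kappa \in \cX$ there is a probability measure $\nu_\kappa$ on $\bT$, invariant under $\Zp^*$ and concentrated on $\overline{\mathbb{Q}}_p^*/p^{\bZ}$, with the following property. Let $k$ run through any sequence of even integers with $k \to \infty$ in $\bR$ and $k \to \kappa$ in $\cX$.
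\begin{enumerate}
\item The image of $\mu_k$ on $\bR \times \bT/\Xi$ converges weakly to the image of $\sigma \otimes \nu_\kappa$.
\item If $\ch(k) \to \infty$, then $\mu_k$ converges weakly to $\sigma \otimes \nu_\kappa$.
\end{enumerate}
\end{theorem}

We comment on the statement and on earlier work.
\begin{enumerate}
\item The invariance of $\nu_\kappa$ means that the $p$-adic digits of $a_p$ are equidistributed. For instance, let $\log$ be the branch of the logarithm with $\log p = 0$, let $m \geq 1$, and let $y, y' \in \Cp$ with $y - y' \in p\Zp$. By part 1 and the compactness of $\cX$,
\[
  \#\{a_p : \log a_p \equiv y \bmod p^m\} - \#\{a_p : \log a_p \equiv y' \bmod p^m\} = o(k)
\]
as $k \to \infty$ through \emph{all} even integers. This remains true if $v(a_p)/k$ is confined to an interval.

\item Forgetting the second coordinate gives the distribution of slopes observed by Gouv\^ea. Liu-Truong-Xiao-Zhao \cite{LTXZ} deduced that distribution from their proof of the ghost conjecture of Bergdall-Pollack \cite{BP19}, for $p \geq 11$ and for forms whose residual representation is irreducible but is reducible and very generic at $p$. See \cite{Wan26} for work on the non-generic case. We assume nothing about residual representations, and we do not use the ghost conjecture.

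\item For forms of bounded slope, one has information about the unit part of $a_p$ from Coleman families \cite{Col97} and from explicit reductions of crystalline representations, such as those in \cite{BGR18}. These forms are bounded in number as $k$ varies, so they are invisible in the limit of $\mu_k$.

\item Behind the theorem is a statement about individual eigenvalues (Theorem~\ref{periodic}). For suitable multiples $h$ of $p$, the eigenvalues of slope close to $h$, divided by
\[
  \big(p(p-1)\big)^{h - h/p} \, \frac{a!^2}{(a-h)! \, (a + h/p)!}, \qquad a = \left\lfloor \frac{k - 1 - 2h}{p-1} \right\rfloor,
\]
depend $p$-adically continuously on \emph{both} $k$ and $h$. Ratios of factorials are known to govern the slopes in one exactly solved case, that of $p = 2$, $N = 1$ and weight $0$, by Buzzard-Calegari \cite{BC05}.

\item The condition in part 2 is mild, since only $O((\log X)^C)$ weights $k \leq X$ have $\ch(k) \leq C$. It is used for just one character of $\Zp^*$, the Legendre symbol, and we do not know whether it can be removed. We also do not give a closed formula for the image of $\nu_\kappa$ on $\Cp^*/\Qp^*$, which determines $\nu_\kappa$.
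\end{enumerate}

\section{Notation}

\begin{itemize}
\item $\cO$ is the ring of integers of $\Cp$, and $\omega$ is the Teichm\"uller character. The slope of a number is its valuation. Eigenvalues are always counted with multiplicity.
\item $G = \GL_2(\Qp)/p^{\bZ}$ and $K = \GL_2(\Zp)$. The Iwahori subgroup $I$ consists of the $\mat{a}{b}{c}{d} \in K$ with $p \mid b$, and $I_1$ is its pro-$p$ Sylow subgroup.
\item $\beta = \mat{0}{p}{1}{0}$. For $0 \leq b < p$, we put $s_b = \mat{0}{1}{1}{b}$ and $u_b = \beta s_b = \mat{p}{pb}{0}{1}$. The matrices $1, s_0, \ldots, s_{p-1}$ represent $K/I$, and $I u_0 I$ is the disjoint union of the $u_b I$.
\item $S$ is the group of diagonal matrices with Teichm\"uller entries. In $G$ we have the subgroups $W = S \rtimes \langle \beta \rangle$, of order prime to $p$, and $\cN = I \rtimes \langle \beta \rangle = I_1 \rtimes W$.
\item $\Lambda(\cdot)$ is the completed group ring over $\Zp$. Homomorphisms are continuous.
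\item $w = k - 1$ is odd. $V_w$ is the space of polynomials over $\Qp$ of degree less than $w$, with the action
\begin{equation}\label{action}
  \left( \mat{a}{b}{c}{d} f \right)(z) = (bz + d)^{w-1} f\left( \frac{az + c}{bz + d} \right).
\end{equation}
\item $\cW$ is the set of positive integers in a fixed odd residue class modulo $p - 1$. From Section~\ref{lattices} on, the letters $w$, $w'$, $w_i$ denote elements of $\cW$.
\item $R = \Zp\langle x \rangle$ is the ring of restricted power series, with the Gauss valuation $v$. A bar denotes reduction modulo $p$.
\item $\lambda(j) = j - \lfloor j/p \rfloor$.
\item $h$ is a positive multiple of $p$. The sets
\[
  Z_h^+ = \cW \cap \big(2h, (p+1)h\big), \qquad Z_h^- = \cW \cap \big((p+1)h/p, \, 2h\big)
\]
have $h$ and $h/p$ elements, respectively. We put $Z_h = Z_h^+ \cup Z_h^-$ and
\[
  \gamma_h(x) = p^{\lambda(h)} \prod_{w \in Z_h^+} (x - w) \prod_{w \in Z_h^-} (x - w)^{-1}.
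\]
If $w > (p+1)h$ and $a = \lfloor \frac{w - 2h}{p-1} \rfloor$, then
\begin{equation}\label{gamma}
  \gamma_h(w) = \big(p(p-1)\big)^{\lambda(h)} \frac{a!^2}{(a-h)! \, (a + h/p)!}, \qquad v(\gamma_h(w)) = h + O(\log w).
\end{equation}
\end{itemize}

\section{Overview}

In Section~\ref{homology} we replace cusp forms by the spaces $\Hom_K(M, V_w)$, where $M$ is a $G$-module which is projective over $\Lambda(K)$. The argument for such an $M$ has four steps.

\begin{enumerate}
\item We write down the matrix of the operator $U$ over the ring $R$ of functions of the weight (Section~\ref{lattices}). For certain leading minors, a confluent Vandermonde determinant gives the number of zeros, and the classical weights account for all of them. This determines these minors up to a unit, and lets us compare every other principal minor with them (Section~\ref{minors}).

\item We deduce that the eigenvalues of slope close to $h$, divided by $\gamma_h(w)$, vary continuously with $w$, uniformly in $h$ (Section~\ref{weight}).

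\item The symmetry $\alpha \mapsto p^w/\alpha$ of the old eigenvalues roughly exchanges $h$ and $w - h$. Using it in two congruent weights, we turn continuity in $w$ into continuity in $h$ (Section~\ref{pivot}).

\item We show that the unit part of $\gamma_h(w)$ is equidistributed as $h$ runs through an arithmetic progression (Section~\ref{factorials}).
\end{enumerate}
These are put together in Section~\ref{final}.

Three ingredients are borrowed. The gluing construction in Lemma~\ref{cover} follows Pa\v{s}k\=unas \cite{Pas10} and Emerton-Pa\v{s}k\=unas \cite{EP10}. The use of the Mahler basis and of the exponents $\lambda(j)$ comes from Liu-Wan-Xiao \cite{LWX17}. Lemma~\ref{corank}, and the plan of studying the principal minors of $U$ through their zeros at classical weights, come from \cite{LTXZ}. The resulting multiplicities are those of the ghost series \cite{BP19}.

\section{Completed homology}\label{homology}

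In this section we reduce the study of cusp forms to that of projective modules.

Let $\cC$ be the category of finitely generated $\Lambda(K)$-modules with a continuous action of $G$ extending that of $K$. We call an object \emph{projective} if it is projective over $\Lambda(K)$. We call it \emph{free of rank $r$} if it is free of rank $r$ over $\Lambda(K)$ and is also free over $\Lambda(\cN)$.

For $M \in \cC$, the group $\GL_2(\Qp)$ acts on $\Hom(M, V_w)$ by $(g\psi)(m) = g\psi(g^{-1}m)$, and $\beta^2$ acts by $p^{w-1}$. Let $\Tr = 1 + \sum_b s_b$ be the trace from $I$-invariants to $K$-invariants. The Hecke operators are
\begin{equation}\label{hecke}
  T_p = \Tr \circ \beta \ \text{ on } \Hom_K(M, V_w), \qquad U = \sum_b u_b = \beta \circ \Tr - \beta \ \text{ on } \Hom_I(M, V_w).
\end{equation}

\begin{lemma}\label{cover}
Every $M \in \cC$ is a quotient of a free object.
\end{lemma}
\begin{proof}
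For large $r$, choose surjections $\Lambda(K)^r \to M$ and $\Lambda(\cN)^{(p+1)r/2} \to M$ of modules over $\Lambda(K)$ and $\Lambda(\cN)$. Both sources are free of rank $(p+1)r$ over the semiperfect ring $\Lambda(I)$. Over this ring, each surjection is the direct sum of a projective cover of $M$ and the zero map on a complement. The two complements are isomorphic by the Krull-Schmidt theorem. So there is an $I$-isomorphism between the two sources which commutes with the maps to $M$. Since $G = K *_I \cN$, it glues the two actions to an action of $G$.
\end{proof}

\begin{proposition}\label{resolution}
There are projective objects $P_0, \ldots, P_n$ of $\cC$ such that, for every odd $w > 1$, there is a $T_p$-equivariant exact sequence
\[
  0 \to H^1(\Gamma_0(N), V_w) \to \Hom_K(P_0, V_w) \to \cdots \to \Hom_K(P_n, V_w) \to 0.
\]
\end{proposition}
\begin{proof}
Let $\tilde{H}_i = H_i(\Gamma_0(N), \Lambda(K))$ be the completed homology of the open modular curves of tame level $\Gamma_0(N)$. These modules lie in $\cC$, and the natural map $H^1(\Gamma_0(N), V_w) \to \Hom_K(\tilde{H}_1, V_w)$ commutes with $T_p$ (see \cite[Sections 2 and 4]{Eme06} for the dual statements).

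The group $\Gamma_0(N)$ acts on a tree with finite quotient and with stabilizers of order prime to $p$. This gives an exact sequence of $\Lambda(K)$-modules
\[
  0 \to \tilde{H}_1 \to C_1 \to C_0 \to \tilde{H}_0 \to 0,
\]
where the $C_i$ are projective and $\Hom_K(C_\bullet, V_w)$ computes $H^*(\Gamma_0(N), V_w)$. As $\Gamma_0(N)$ is dense in $\SL_2(\Zp)$, we have $\Ext^i_{\Lambda(K)}(\tilde{H}_0, V_w) = H^i(\SL_2(\Zp), V_w)$. By \cite{Laz65}, this embeds in $H^i(\mathfrak{sl}_2, V_w)$, which is $0$ for all $i$. Hence the natural map above is an isomorphism, and $\Ext^i_{\Lambda(K)}(\tilde{H}_1, V_w) = 0$ for $i > 0$.

Since $p \geq 5$, the group $K$ has no element of order $p$. So the Noetherian ring $\Lambda(K)$ has finite global dimension \cite{Laz65, Ser65, Bru66}. By Lemma~\ref{cover}, $\tilde{H}_1$ therefore has a finite resolution in $\cC$ by projective objects. Apply $\Hom_K(-, V_w)$ to it.
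\end{proof}

\section{The lattices $\cA^+$ and $\cA^-$}\label{lattices}

From here on we fix a projective $M \in \cC$ and a surjection $F \to M$, with $F$ free of rank $r$. Put $t = (p+1)r$. In this section we describe the matrix of $U$ on $F$ as a function of the weight.

\subsection{Divided powers}

Integral matrices with $p \mid b$ and $d \in \Zp^*$ act on continuous functions $\Zp \to R$ by \eqref{action}, with $(bz + d)^{w-1}$ replaced by $\omega(d)^{w-1} \big((bz+d)/\omega(d)\big)^{x-1}$. This depends only on $\cW$, and we recover \eqref{action} by setting $x = w$. Put $e_n = (pz)^n/n!$ and
\[
  \cA^+ = \prod_{n \geq 0} R \, e_n \subset R\langle z \rangle, \qquad \cA^- = \{ f : f(a + pz) \in \cA^+ \text{ for } 0 \leq a < p \} \simeq (\cA^+)^p.
\]
We give these modules the product topology, and we give each copy of $e_n$ the degree $n$.

Consider a matrix over $R$ whose rows and columns have degrees. We call it \emph{tame} if each entry in a row of degree $i$ and a column of degree $n$ reduces to a polynomial in $\Fp[x]$ of degree at most $i - n$ (so to $0$ if $i < n$). Its \emph{symbol} is the matrix over $\Fp$ formed by the coefficients of $x^{i-n}$. Symbols are block lower triangular. A product of tame matrices is tame, and its symbol is the product of the symbols.

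\begin{lemma}\label{tame}
The ring $\Lambda(I)$ acts on $\cA^+$ and $\cA^-$ by tame matrices. On $\cA^-$ their symbols are block diagonal.
\end{lemma}
\begin{proof}
View elements of $\cA^+$ as series in $y = pz$. A translation $y \mapsto y + pc$ with $c \in \Zp$ sends $e_n$ to $\sum_l \frac{(pc)^l}{l!} e_{n-l}$. So it preserves $\cA^+$ and is the identity modulo $p$. For $u \in \Zp^*$ and $b \in \Zp$, let $\theta_{u,b}$ send $f(y)$ to $(1 + by)^{x-1} f\big(uy/(1 + by)\big)$. Then
\begin{equation}\label{theta}
  \theta_{u,b}(e_n) = u^n \sum_{i \geq n} \binom{i}{n} b^{i-n} (x - n - 1)(x - n - 2) \cdots (x - i) \, e_i.
\end{equation}
Thus $\theta_{u,b}$ is tame, with symbol $\big(u^n \binom{i}{n} b^{i-n}\big)_{i,n}$.

An element of $I$ acts on $\cA^+$ as the product of a translation, an operator $\theta_{u,b}$ and a scalar in $\Zp^*(1 + pR)$. On $\cA^-$, use the coordinate $y = z - a$ on $a + p\Zp$. An element of $I$ permutes the $p$ factors, and maps one to another by a product of the same kind, now with $p \mid b$. This proves the lemma for $I$. It follows for $\Lambda(I)$ by continuity.
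\end{proof}

\begin{lemma}\label{mahler}
Let $q_j = p^{\lfloor j/p \rfloor} \binom{z}{j}$.
\begin{enumerate}
\item We have $e_j = \sum_{i \leq j} Y_{ij} \, p^{\lambda(i)} q_i$, with $Y_{jj} = 1$ and $v(Y_{ij}) \geq \frac{3}{4}(j - i)$.
\item The $q_j$ lie in $\cA^-$. If $q_j$ is given the degree $\lfloor j/p \rfloor$, then the matrix of their coordinates is tame, and its symbol is block diagonal and invertible.
\end{enumerate}
\end{lemma}
\begin{proof}
From $\exp(pzX) = \sum_i \binom{z}{i} (\exp(pX) - 1)^i$, we see that $Y_{ij}$ is the coefficient of $X^{j-i}$ in $\big(\sum_{n \geq 0} p^n X^n/(n+1)!\big)^i$. Part 1 follows, because $v((n+1)!) \leq n/(p-1) \leq n/4$. Inverting the matrix $(Y_{ij})$, we also see that $p^n \binom{z}{n} \equiv e_n$ modulo $p\cA^+$.

Write $j = pn + s$ with $0 \leq s < p$. Up to a unit, $q_j$ is $\frac{1}{n!} \prod_{i < j} (z - i)$. Replace $z$ by $a + pz$. The factors with $i < pn$ and $i \equiv a \bmod p$, together with $1/n!$, give $p^n \binom{z}{n}$. The other factors give a polynomial in $pz$ with integer coefficients, whose constant term is $(-1)^n a(a-1) \cdots (a - s + 1)$ modulo $p$. As $0 \leq a, s < p$ vary, these constants form an invertible matrix over $\Fp$.
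\end{proof}

\subsection{The matrix of $U$}

Since $u_b$ maps $\cA^-$ to $\cA^+$, the sum $U = \sum_b u_b$ defines a map $\Hom_I(F, \cA^-) \to \Hom_I(F, \cA^+)$. Since $\cA^+ \subset \cA^-$, it restricts to an operator on $\Hom_I(F, \cA^+)$. We now choose a basis of this module.

As $[\cN : I] = 2$, the module $M$ is projective over $\Lambda(\cN)$. So $F = M \oplus M'$ as $\cN$-modules, where $M'$ is the kernel of $F \to M$. Lift the $I_1$-coinvariants of $M$ and $M'$ to $W$-stable $\Zp$-submodules $M_0$ and $M'_0$. Then $F_0 = M_0 \oplus M_0'$ is free over $\Zp[W]$, and $F = \Lambda(I_1) \otimes F_0$ by Nakayama's lemma. Choose bases of $M_0$ and $M_0'$ which consist of eigenvectors for $S$ and are permuted by $\beta$ up to sign. We have
\[
  \Hom_I(F, \cA^+) = \Hom_S(F_0, \cA^+) = \prod_{n \geq 0} \Hom_S(F_0, R \, e_n).
\]
Let $\cI$ be the set of pairs $j = (n, m)$, where $m$ is one of the chosen basis vectors and $S$ acts on $m$ and $e_n$ by the same character. To $j$ we attach the homomorphism which sends $m$ to $e_n$ and the other basis vectors to $0$. We put $|j| = n$ and call it the degree of $j$. There are $t$ indices of each degree.

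The indices with $m \in M_0$ form a subset $\cI_M$, which spans the $U$-stable submodule $\Hom_I(M, \cA^+)$. The number of elements of $\cI_M$ of degree $n$ depends only on $n$ modulo $p - 1$. Let $t_M$ be its mean value.

In weight $w$ we have $\beta z^n = (pz)^{w-1-n}$. So on $\Hom_I(F, V_w)$, which is spanned by the indices of degree less than $w$, the operator $\beta$ sends the basis vector $j$ to a multiple of a basis vector $j^*$. Here $j \mapsto j^*$ is an involution, depending on $w$, with
\[
  |j| + |j^*| = w - 1.
\]

For finite sets $J_1, J \subset \cI$, we write $U(J_1, J)$ for the submatrix with rows $J_1$ and columns $J$. Put $\lambda(J) = \sum_{j \in J} \lambda(|j|)$ and $J_h = \{ j \in \cI : |j| < h \}$.

\begin{proposition}\label{factor}
The matrix of $U$ is a product $BDY$ with the following properties.
\begin{enumerate}
\item $D$ is diagonal, with entries $p^{\lambda(|j|)}$.
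\item $Y$ is block upper triangular over $\Zp$, its diagonal blocks are identity matrices, and $v(Y_{ij}) \geq \frac{3}{4}(|j| - |i|)$.
\item $B$ has entries in $R$, and $\deg \bar{B}_{ij} \leq |i| - \lfloor |j|/p \rfloor$.
\item For every $h$, the polynomial $\det \bar{B}(J_h, J_h)$ has degree exactly $\lambda(J_h)$.
\end{enumerate}
\end{proposition}
\begin{proof}
These properties survive a change of basis by an element of $\GL_t(\Zp)$ in each degree. We may therefore use a $\Zp[S]$-basis of $F_0$ to identify $\Hom_I(F, \cA^\pm)$ with $(\cA^\pm)^t$. Let the columns of $B$ be the images under $U$ of the $q_j$, placed in each of the $t$ factors. Then $U = BDY$ with 1 and 2, by Lemma~\ref{mahler}.

To study $B$ we use two other $\Lambda(I)$-bases of $F$. Let $m_1, \ldots, m_r$ be a $\Lambda(K)$-basis, and let $s$ run over representatives of $K/I$. We use the basis $s^{-1} m_l$ for the source $\Hom_I(F, \cA^-)$ and the basis $\beta s^{-1} m_l$ for the target. We have
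\[
  (U\psi)(\beta s^{-1} m_l) = \sum_b \theta_{1,b} \big( \psi(s_b^{-1} s^{-1} m_l)|_{p\Zp} \big),
\]
where the restriction is viewed as a series in $y \in p\Zp$. Write $s_b^{-1} s^{-1} = g s'^{-1}$, with $g \in I$ and $s'$ a representative. As $b$ varies, $s'$ runs over the representatives other than $s$. The restriction of $g\psi(s'^{-1} m_l)$ to $p\Zp$ comes from the restriction of $\psi(s'^{-1} m_l)$ to a single residue disc. That disc is given by the bottom row of $g$ modulo $p$, which is the top row of $s^{-1}s'$, and this row determines the coset $I s^{-1} s'$. So for fixed $s'$, the $p$ choices of $s$ use each of the $p$ residue discs once.

By Lemmas~\ref{tame} and \ref{mahler}, it follows that $B$ is tame when $q_j$ has degree $\lfloor j/p \rfloor$, which is 3. Moreover, its symbol is $P \cdot V^{\oplus t} \cdot P'$. Here $P$ is block lower triangular with invertible diagonal blocks, $P'$ is block diagonal and invertible, and by \eqref{theta} the matrix $V$ has the entry $\binom{i}{n} b^{i-n}$ in row $i$ and column $(n, b)$. The submatrix of $V$ with $i < h$ and $n < h/p$ is invertible, because a non-zero polynomial of degree less than $h$ cannot vanish to order $h/p$ at every point of $\Fp$. So the $J_h \times J_h$ part of the symbol of $B$ is invertible. Its determinant is the coefficient of $x^{\lambda(J_h)}$ in $\det \bar{B}(J_h, J_h)$, and 4 follows.
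\end{proof}

By the \emph{eigenvalues of $U$ in weight $w$} we mean the reciprocals of the zeros of
\begin{equation}\label{fredholm}
  \sum_{J \subset \cI_M} \det U(J, J)(w) \, (-X)^{\# J}.
\end{equation}

\begin{lemma}\label{old}
\begin{enumerate}
\item The map $\alpha \mapsto \alpha + p^w/\alpha$ matches the eigenvalues of $U$ in weight $w$ of slope less than $\frac{w-1}{2}$ with the eigenvalues of $T_p$ on $\Hom_K(M, V_w)$ of slope less than $\frac{w-1}{2}$.
\item The map $\alpha \mapsto p^w/\alpha$ matches the eigenvalues of $U$ in weight $w$ with slope in $(0, \frac{w-1}{2})$ with those with slope in $(\frac{w+1}{2}, w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Replacing $e_n$ by $z^n$ does not change principal minors. In weight $w$, each $u_b$ maps $\Zp\langle z \rangle$ into $\Zp[[pz]]$, so in the new basis the rows of degree $n$ are divisible by $p^n$. Thus \eqref{fredholm} is the Fredholm series of a compact operator \cite{Ser62}, and the eigenvalues of slope less than $w$ all come from the stable subspace $\Hom_I(M, V_w)$. On this subspace, $(1 + X\beta)^{-1} = (1 - X\beta)/(1 - p^{w-1}X^2)$. Hence \eqref{hecke} gives
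\[
  \det(1 - XU) = \det(1 + X\beta) \cdot \det\left( \frac{1 - XT_p + p^w X^2}{1 - p^{w-1} X^2} \ \Big| \ \Hom_K(M, V_w) \right).
\]
Both parts follow, since the eigenvalues of $\beta$ have slope $\frac{w-1}{2}$.
\end{proof}

\section{The minors of $U$}\label{minors}

In this section $h$ is fixed. We compute $\tau_h = \det U(J_h, J_h)$ up to a unit and compare the other principal minors with it.

For $j \in \cI$, let $\delta(j) = |j| - h$ if $|j| \geq h$, and $\delta(j) = h - 1 - |j|$ otherwise. For a finite set $J \subset \cI$, put
\[
  J^+ = J \setminus J_h, \quad J^- = J_h \setminus J, \quad \delta(J) = \sum_{j \in J^+ \cup J^-} \delta(j), \quad n(J) = \# J - th,
\]
and $\lambda_h(J) = \lambda(J_h) + n(J)\lambda(h)$.

\begin{lemma}\label{size}
If $\# J_1 = \# J$, then $v(\det U(J_1, J)) \geq \lambda_h(J) + \frac{3}{4}\delta(J)$. If $\delta(J) = 0$, then $p^{-\lambda_h(J)} \det U(J_1, J)$ reduces to $\det \bar{B}(J_1, J)$.
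\end{lemma}
\begin{proof}
By the Cauchy-Binet formula,
\[
  \det U(J_1, J) = \sum_{J'} \det B(J_1, J') \, p^{\lambda(J')} \det Y(J', J).
\]
Since $p \mid h$, we have $|\lambda(|j|) - \lambda(h)| = \lambda(\delta(j)) \geq \frac{3}{4}\delta(j)$. As $\lambda$ is non-decreasing, this gives $\lambda(J') \geq \lambda_h(J) + \frac{3}{4}\delta(J')$. If $\det Y(J', J) \neq 0$, there is a bijection $J \to J'$ which does not raise any degree. Let $s$ be the total drop in degree. Then $\delta(J') \geq \delta(J) - s$ and $v(\det Y(J', J)) \geq \frac{3}{4}s$, and $s > 0$ unless $J' = J$. Both claims follow.
\end{proof}

\begin{lemma}\label{corank}
The order of vanishing of $\det U(J_1, J)$ at $x = w$ is at least
\[
  \#\{ j \in J : |j| < w, \ j^* \notin J_1 \} - rw.
\]
\end{lemma}
\begin{proof}
By \eqref{hecke}, at $x = w$ the columns of $U(J_1, J)$ counted here agree with those of $\beta \circ \Tr$. The rank of this operator is at most $\dim \Hom_K(F, V_w) = rw$. A determinant vanishes at a point to order at least the corank of the matrix there.
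\end{proof}

Put $m_h(w) = r((p+1)h - w)$ for $w \in Z_h^+$, and $m_h(w) = r(pw - (p+1)h)$ for $w \in Z_h^-$.

\begin{proposition}\label{leading}
We have $\sum_{w \in Z_h} m_h(w) = \lambda(J_h)$, and up to a unit of $R$,
\[
  \tau_h = p^{\lambda(J_h)} \prod_{w \in Z_h} (x - w)^{m_h(w)}.
\]
\end{proposition}
\begin{proof}
Choose $0 < i < p - 1$ with $2h + i \in \cW$. Then $(p+1)h/p + i \in \cW$ too, so
\[
  \sum_{w \in Z_h} m_h(w) = r\sum_{l = 0}^{h-1} \big((p-1)(h - l) - i\big) + r\sum_{l = 0}^{h/p - 1} p\big(i + (p-1)l\big) = \frac{r(p^2 - 1)h^2}{2p}.
\]
This equals $t\big(\binom{h}{2} - p\binom{h/p}{2}\big) = \lambda(J_h)$. By Lemma~\ref{corank}, $\tau_h$ vanishes at $w \in Z_h$ to order at least $t\min(h, w - h) - rw = m_h(w)$. By Lemma~\ref{size} and Proposition~\ref{factor}, $p^{-\lambda(J_h)}\tau_h$ lies in $R$ and its reduction has degree $\lambda(J_h)$. Its quotient by the product therefore reduces to a non-zero constant.
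\end{proof}

Now consider the ratios
\[
  \phi_J = \frac{\det U(J, J)}{\tau_h \, \gamma_h^{n(J)}}.
\]
The next proposition says that their poles lie close to $2h$ when $\delta(J)$ is small.

\begin{proposition}\label{ratio}
We can write $\phi_J = G_J/\Pi_J$, where $G_J \in R$ satisfies $v(G_J) \geq \frac{3}{4}\delta(J)$ and $\Pi_J = \prod_{w \in Z_h} (x - w)^{\pi(w)}$. For $w \in Z_h^{\pm}$ and $\ell = |w - 2h|$, the exponent $\pi(w) \geq 0$ satisfies
\begin{align}
  \pi(w) &\leq 2 \, \#\{ j \in J^{\pm} : 2\delta(j) + 1 \geq \ell \}, \label{pole1} \\
  (\ell - 1)\pi(w) &\leq 2 \sum_{j \in J^{\pm}} \min(\delta(j), \ell - 1). \label{pole2}
\end{align}
\end{proposition}
\begin{proof}
For $w \in Z_h^+$, let $\pi(w)$ be the number of $j \in J$ such that $|j| \geq w$ or $j^* \in J$. By Lemma~\ref{corank}, $\det U(J, J)$ vanishes at $w$ to order at least
\[
  \# J - \pi(w) - rw = m_h(w) + n(J) - \pi(w).
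\]
For $w \in Z_h^-$, let $\pi(w)$ be the number of $j \notin J$ with $|j| < w$ and $j^* \notin J$. At least $tw - \# J - \pi(w)$ indices $j \notin J$ of degree less than $w$ have $j^* \in J$. So the order of vanishing is at least
\[
  tw - \# J - \pi(w) - rw = m_h(w) - n(J) - \pi(w).
\]
By Proposition~\ref{leading}, $G_J = \phi_J \Pi_J$ lies in $R[1/p]$. Lemma~\ref{size} bounds its valuation.

Split the indices counted by $\pi(w)$ into orbits of $j \mapsto j^*$, treating an index of degree at least $w$ as an orbit by itself. We have $|j| + |j^*| = 2h \pm \ell - 1$. Hence each orbit either contains some $j \in J^{\pm}$ with $\delta(j) \geq \ell$, or lies in $J^{\pm}$ and satisfies $\delta(j) + \delta(j^*) = \ell - 1$. In both cases \eqref{pole1} and \eqref{pole2} hold for the contribution of the orbit. Sum over the orbits.
\end{proof}

\begin{proposition}\label{product}
If $\delta(J) = 0$, then $\bar{\phi}_J = \bar{\phi}_{J \cap J_h} \, \bar{\phi}_{J \cup J_h}$ in $\Fp(x)$.
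\end{proposition}
\begin{proof}
Let $J'$ be obtained from $J_h$ by replacing an index of degree $h - 1$ by one of degree $h$. For the minor $\det U(J_h, J')$ and $w \in Z_h$, the set in Lemma~\ref{corank} consists of the $j \in J'$ with $|j| < w - h$. It has the same size as for $J_h$, because $w \neq 2h$. By Lemma~\ref{size}, $\det \bar{B}(J_h, J')$ is therefore divisible by $\prod_w (x - w)^{m_h(w)}$, which has degree $\lambda(J_h)$. But by Proposition~\ref{factor}, its degree is at most $\lambda(J_h) - 1$. So it is $0$.

By Cramer's rule, in the rows $J_h$ of $\bar{B}$ each column of degree $h$ is an $\Fp(x)$-linear combination of the columns of degree at most $h - 2$. Subtract these combinations, and call the result $B'$. A set $J$ with $\delta(J) = 0$ contains all the indices of degree at most $h - 2$ and none of degree more than $h$. For such $J$ we get
\[
  \det \bar{B}(J, J) = \det B'(J, J) = \det \bar{B}(J \cap J_h, J \cap J_h) \cdot \det B'(J^+, J^+).
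\]
Apply this to $J$ and to $J \cup J_h$, and use Lemma~\ref{size}.
\end{proof}

\section{Analysis of the eigenvalues as the weight varies}\label{weight}

We now evaluate the $\phi_J$ at weights which are $p$-adically far from their poles.

\subsection{Admissible pairs}

Fix an integer $L \geq 2$ and put $Q = (p-1)p^L$. Whenever an integer $L' \geq L$ appears, we put $Q' = (p-1)p^{L'}$. Given $w$, let $c = c(w)$ be the integer with $-p < c \leq p$ and $c \equiv w - Q/2 \bmod 2p$.

\begin{definition}
An integer $\Delta \equiv Q/2 \bmod Q$ is \emph{regular} if $|\Delta - n| \geq 4p \, v(n)$ for all non-zero $n \in Q\bZ$. A \emph{pivot} for $w$ is a positive integer $h$ with $w - 2h - c \equiv Q/2 \bmod Q$. The pair $(w, h)$ is \emph{admissible} if $h$ is a pivot, $w - 2h - c$ is regular and $w \notin Z_h$.
\end{definition}

The pivots for $w$ are multiples of $p$, and they form an arithmetic progression with difference $Q/2$.

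\begin{lemma}\label{density}
\begin{enumerate}
\item Among the positive integers congruent to $Q/2$ modulo $Q$, the upper density of the irregular ones tends to $0$ as $L \to \infty$.
\item Let $L'$ be large enough, and let $\Delta_0 \geq 4pL'$ be regular. Among the positive integers congruent to $\Delta_0$ modulo $Q'$, the irregular ones have upper density less than $1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
An integer $n$ with $v(n) = e$ makes at most $1 + 8pe/Q'$ members of a class modulo $Q'$ irregular. Only $e = O(\log X)$ can affect the members in $[1, X]$. So for $e_0 \geq L'$, the members made irregular by some $n$ with $v(n) > e_0$ have upper density at most
\[
  \sum_{e > e_0} (1 + 8pe/Q') \, p^{L' - e}.
\]
For part 1, take $L' = L$ and $e_0 = \lfloor Q/8p \rfloor$. Smaller valuations do not matter, since $|\Delta - n| \geq Q/2$. For part 2, take $e_0 = L'$. The sum then tends to $1/(p-1)$ as $L' \to \infty$. If some $n$ with $v(n) \leq L'$ made $\Delta \equiv \Delta_0$ irregular, then $n + \Delta_0 - \Delta$ would be non-zero and would make $\Delta_0$ irregular.
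\end{proof}

\begin{lemma}\label{loss}
If $(w, h)$ is admissible, then $v(\Pi_J(w)) \leq \frac{1}{2}\delta(J)$ for all $J$, and $v(\gamma_h(w)) > h/2$.
\end{lemma}
\begin{proof}
Let $n$ be a non-zero multiple of $p - 1$ with $e = v(n) \geq 1$. If $e < L$, then $w - 2h - c$ is an odd multiple of $(p-1)p^e/2$, so it is at least that far from $n$. If $e \geq L$, we use regularity. Since $|c| \leq p$, we find that
\begin{equation}\label{far}
  |w - 2h - n| \geq 5 \ \text{ if } e = 1, \qquad |w - 2h - n| \geq 4pe - p \geq 17e \ \text{ if } e \geq 2.
\end{equation}

Fix a sign. Let $w_1, w_2, \ldots$ be the elements of $Z_h^{\pm}$ which are congruent to $w$ modulo $p$, ordered by their distances $\ell_1 < \ell_2 < \cdots$ from $2h$. So $\ell_{i+1} = \ell_i + p(p-1)$. Put $v_i = v(w - w_i)$. We claim that
\begin{equation}\label{sums}
  v_1 \leq \frac{\ell_1 - 1}{4}, \qquad v_1 + \cdots + v_s \leq \frac{\ell_s - 1}{8} \ \text{ for } s \geq 2.
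\end{equation}
The first bound follows from \eqref{far}. For $s \geq 2$ we have $\ell_s - 1 \geq 20$, so \eqref{far} shows that the largest of $v_1, \ldots, v_s$ is at most $(\ell_s - 1)/16$. The $w - w_i$ are consecutive multiples of $p(p-1)$, so the other $v_i$ add up to at most
\[
  (s - 1) + v((s-1)!) \leq \frac{p(s-1)}{p-1} \leq \frac{\ell_s - 1}{(p-1)^2} \leq \frac{\ell_s - 1}{16}.
\]

Now bound $\sum_i \pi(w_i) v_i$ using \eqref{pole2} for $i = 1$ and \eqref{pole1} for $i \geq 2$. The result is a sum over $j \in J^{\pm}$. If no $i \geq 2$ has $\ell_i \leq 2\delta(j) + 1$, then $j$ contributes at most $2\delta(j)v_1/(\ell_1 - 1) \leq \delta(j)/2$. Otherwise let $s$ be the largest such $i$. Then $j$ contributes at most $2(v_1 + \cdots + v_s) \leq (\ell_s - 1)/4 \leq \delta(j)/2$. This proves the first statement.

On $Z_h^-$ we have $\ell_i < h$. So \eqref{sums} gives $v(\gamma_h(w)) \geq \lambda(h) - h/4 > h/2$.
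\end{proof}

\subsection{The eigenvalues near a pivot}

Fix $m \geq 1$. For $C > 0$, let $\cE_C(w, h)$ be the multiset formed by the classes in $\Cp^*/(1 + p^m\cO)$ of the numbers $\alpha/\gamma_h(w)$, where $\alpha$ runs over the eigenvalues of $U$ in weight $w$ with $|v(\alpha/\gamma_h(w))| \leq C$.

\begin{theorem}\label{local}
\begin{enumerate}
\item If $(w, h)$ is admissible, then $U$ has $t_M h + O(1)$ eigenvalues in weight $w$ of slope less than $v(\gamma_h(w))$. The implied constant depends only on $p$ and $t$.
\item Given $C$, the following holds for all large $L'$. If $(w, h)$ and $(w', h)$ are admissible and $w \equiv w' \bmod Q'$, then $\cE_C(w, h) = \cE_C(w', h)$.
\end{enumerate}
\end{theorem}
\begin{proof}
For $(w, h)$ admissible, consider the Laurent series
\[
  \Phi_{w,h}(X) = \sum_{J} \phi_J(w) \, (-X)^{n(J)},
\]
where $J$ runs over the finite sets with $J^+ \cup J^- \subset \cI_M$. The matrix $U$ is block triangular with respect to $\cI_M$ and its complement, and $\tau_h(w) \neq 0$. So $\Phi_{w,h}$ is a non-zero monomial times the series \eqref{fredholm} evaluated at $X/\gamma_h(w)$. Its zeros in $\Cp^*$ are the numbers $\gamma_h(w)/\alpha$.

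Proposition~\ref{ratio} and Lemma~\ref{loss} give $v(\phi_J(w)) \geq \delta(J)/4$. Since there are $t$ indices of each degree, the coefficient of $X^n$ in $\Phi_{w,h}$ lies in $\Zp$ and has valuation at least
\begin{equation}\label{decay}
  \frac{1}{4} \sum_{0 \leq i < |n|} \lfloor i/t \rfloor.
\end{equation}
Modulo $p$, only the sets with $\delta(J) = 0$ contribute. For these, $\Pi_J(w)$ is a unit, so we may set $x = w$ in Proposition~\ref{product}. Thus $\bar{\Phi}_{w,h}$ is the product of a polynomial in $X^{-1}$ and a polynomial in $X$, both with constant term $1$. In particular it is not zero.

Let $n_0$ be the lowest exponent in $\bar{\Phi}_{w,h}$. Then $|n_0| \leq t$. By the theory of Newton polygons, the number of eigenvalues of slope less than $v(\gamma_h(w))$ is $\#(J_h \cap \cI_M) + n_0$. This proves part 1.

The Laurent series over $\Zp$ which satisfy \eqref{decay} and are non-zero modulo $p$ form a compact set. By the continuity of roots, the multiset of zeros with $|v(X)| \leq C$, taken modulo $1 + p^m\cO$, is a locally constant function on this set. So there is an $m'$ such that it depends only on the series modulo $p^{m'}$. Take $L' \geq 5m'$. If $\delta(J) \geq 4m'$, then $\phi_J(w)$ and $\phi_J(w')$ are both $0$ modulo $p^{m'}$. Otherwise,
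\[
  \phi_J(w) - \phi_J(w') = \frac{G_J(w)\Pi_J(w') - G_J(w')\Pi_J(w)}{\Pi_J(w)\Pi_J(w')}
\]
has valuation at least $L' - \delta(J) \geq m'$. Hence $\Phi_{w,h} \equiv \Phi_{w',h} \bmod p^{m'}$, which proves part 2.
\end{proof}

\section{Analysis of the eigenvalues as the pivot varies}\label{pivot}

We keep $L$ and $m$ fixed, and extend part 2 of Theorem~\ref{local} to pairs with different pivots.

Let $A \geq 1$ be an integer. We call $(w, h)$ \emph{$A$-generic} if no multiple of $p^A$ lies within distance $pQ$ of one of the integers
\begin{equation}\label{three}
  w - 2h, \qquad w - (p+1)h, \qquad pw - (p+1)h.
\end{equation}
This depends only on $(w, h)$ modulo $p^A$. For any $w$, the density of the pivots which are not $A$-generic is at most $3(2pQ + 1)p^{L - A}$.

Let $(w, h)$ be admissible with $w > (p+1)(h + p)$, and put $h^* = w - h - c$. Then $w - 2h^* - c = -(w - 2h - c)$ and $w < (p+1)h^*/p$. So $(w, h^*)$ is admissible too. Put
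\[
  \rho(w, h) = p^{-w} \gamma_h(w) \gamma_{h^*}(w).
\]
The next lemma says that the large factorials in this product cancel.

\begin{lemma}\label{rho}
For $A$-generic pairs as above, $|v(\rho(w, h))|$ is bounded in terms of $A$ and $p$. If $L'$ is large enough, then the class of $\rho(w, h)$ modulo $1 + p^m\Zp$ depends only on $(w, h)$ modulo $Q'$.
\end{lemma}
\begin{proof}
Let $a = \lfloor \frac{w - 2h}{p-1} \rfloor$ and $b = \lfloor \frac{2h^* - w}{p-1} \rfloor = \lfloor \frac{w - 2h - 2c}{p-1} \rfloor$. As in \eqref{gamma}, and since $\lambda(h^*)$ is even,
\[
  \gamma_{h^*}(w) = \big(p(p-1)\big)^{\lambda(h^*)} \frac{(b + h^*)! \, (b - h^*/p)!}{b!^2}.
\]
Put $a_1 = a + h/p$ and $b_1 = b - h^*/p$, so that $a_1 - b_1 = a - b + (w - c)/p$. Then $b + h^* = pa_1 + i$ and $a - h = pb_1 + i'$, where
\[
  i = b - a - c + \big(w - 2h - (p-1)a\big), \qquad i' = a - b + c + \big(w - 2h - 2c - (p-1)b\big).
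\]
The integers $c$, $a - b$, $i$ and $i'$ are at most $3p$ in absolute value, and depend only on $(w, h)$ modulo $Q$. Let $\Gamma(n) = (pn)!/(p^n n!)$ be the product of the integers up to $pn$ which are prime to $p$. We obtain
\[
  \rho(w, h) = p^{a - b - c} \, (p-1)^{(p-1)(w - c)/p} \cdot \frac{\Gamma(a_1)}{\Gamma(b_1)} \cdot \frac{a!^2}{b!^2} \cdot \frac{(pa_1 + i)!}{(pa_1)!} \cdot \frac{(pb_1)!}{(pb_1 + i')!}.
\]
The last three ratios are products of $O(p)$ factors $n^{\pm 1}$, where $(p-1)n$ is within $pQ$ of one of the integers \eqref{three}. So each such $n$ has $v(n) < A$. This gives the first claim.

Now change $w$ and $h$ by multiples of $Q'$. Then $a$, $b$, $a_1$, $b_1$ and each $n$ change by multiples of $p^{L'-1}$, and the parity of $a_1 - b_1$ does not change. By Wilson's theorem for prime powers, $(-1)^n\Gamma(n)$ modulo $p^m$ depends only on $n$ modulo $p^m$. So it suffices to take $L' > A + m$.
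\end{proof}

\begin{theorem}\label{periodic}
Given $A$ and $C$, the following holds for all large $L'$. Let $(w, h)$ and $(w', h')$ be admissible and $A$-generic, with $w > (p+1)h$, $w' > (p+1)h'$ and $h, h' \geq Q'$. If $(w, h) \equiv (w', h') \bmod Q'$, then
\[
  \cE_C(w, h) = \cE_C(w', h').
\]
\end{theorem}
\begin{proof}
By part 2 of Lemma~\ref{density}, there are arbitrarily large $w_1 \equiv w \bmod Q'$ such that, with $w_2 = w_1 + h' - h$, both $(w_1, h)$ and $(w_2, h')$ are admissible. By Theorem~\ref{local}, it is enough to show that $\cE_C(w_1, h) = \cE_C(w_2, h')$.

These two pairs have the same reflected pivot
\[
  h^* = w_1 - h - c = w_2 - h' - c.
\]
Let $C'$ be the sum of $C$ and the bound in Lemma~\ref{rho}. For large $L'$, Theorem~\ref{local} gives $\cE_{C'}(w_1, h^*) = \cE_{C'}(w_2, h^*)$.

We may assume that $Q' > 2C$. By Lemma~\ref{loss} and \eqref{gamma}, for large $w_1$ the slopes within $C$ of $v(\gamma_h(w_1))$ all lie in $(0, \frac{w_1 - 1}{2})$. By part 2 of Lemma~\ref{old}, the multiset $\cE_C(w_1, h)$ thus consists of the classes
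\[
  \big(\rho(w_1, h) \, y\big)^{-1}, \qquad y \in \cE_{C'}(w_1, h^*), \quad |v(\rho(w_1, h) \, y)| \leq C.
\]
The same holds for $(w_2, h')$. Finally, $\rho(w_1, h)$ and $\rho(w_2, h')$ have the same class by Lemma~\ref{rho}.
\end{proof}

\section{The unit part of $\gamma_h(w)$}\label{factorials}

This section is elementary. The unit part of $n!$ modulo $p^m$ is a well studied automatic sequence, see \cite{Sob18} and the references there. We need a correlation estimate for it along three linear forms, uniformly in their constant terms.

Let $\chi$ be a non-trivial complex character of $(\bZ/p^m\bZ)^*$. Extend it to $\Qp^*$ by $\chi(p) = 1$.

\begin{proposition}\label{digits}
Fix $Q'$, a residue class $\eta$ modulo $Q'$ with $p \mid \eta$, and $0 < \xi < \frac{1}{p+1}$. Let $w \to \infty$. If $\chi^2 = 1$, assume that $\ch(w + 1) \to \infty$. Then
\[
  \sum_{0 < h \leq \xi w, \ h \equiv \eta} \chi(\gamma_h(w)) = o(w).
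\]
\end{proposition}
\begin{proof}
Write $g(h) = \chi(\gamma_h(w))$. In the notation of \eqref{gamma}, let $(n_1, n_2, n_3) = (a, \, a - h, \, a + h/p)$. Put
\[
  (c_1, c_2, c_3) = \big(2p^{m+1}, \ (p+1)p^{m+1}, \ (p+1)p^m\big), \qquad H_e = (p-1)p^{m + 1 + e}.
\]
Adding $H_e$ to $h$ lowers $n_i$ by $c_i p^e$. We will show that $g$ oscillates under these shifts, independently for widely separated $e$.

\smallskip
\emph{The effect of one shift.} Among $c_i p^e$ consecutive positive integers, consider those of a given valuation less than $e$. Their unit parts cover $(\bZ/p^m\bZ)^*$ an even number of times, so their product is $1$ modulo $p^m$. Hence only the multiples of $p^e$ contribute to $\chi(n_i!/(n_i - c_i p^e)!)$. For $y \in \Zp^3$, define
\[
  R_y(s) = \frac{R_1(s)^2}{R_2(s) R_3(s)}, \qquad R_i(s) = \prod_{l = 0}^{c_i - 1} (y_i - l - c_i s).
\]
With $y(h, e) = (\lfloor n_i/p^e \rfloor)_i$, we get
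\begin{equation}\label{shift}
  \frac{g(h + sH_e)}{g(h + (s+1)H_e)} = \chi\big(R_{y(h,e)}(s)\big)
\end{equation}
for integers $s \geq 0$, as long as $(p+1)(h + (s+1)H_e) < w$.

\smallskip
\emph{Oscillation.} Call $y$ \emph{active} if there is an integer $s \geq 0$ with $R_1R_2R_3(s) \neq 0$ and $\chi(R_y(s)) \neq 1$. For each $s$ this is an open condition on $y$. If $R_y$ has a zero or pole $s_1 \in \Zp$ of order $f$ with $\chi^f \neq 1$, then $y$ is active, since near $s_1$ the function $\chi(R_y(s))$ is a constant times $\chi(s - s_1)^{\pm f}$.

Let $y_i'$ be obtained from $y_i$ by deleting its lowest $v(c_i)$ digits. The roots of $R_i$ are simple. Exactly two roots of $R_1$ lie in $\Zp$. For $i = 2, 3$, the roots of $R_i$ in $\Zp$ are the $p + 1$ numbers $(y_i' - l)/(p+1)$ with $0 \leq l \leq p$. So $R_y$ always has a pole of order $1$ or $2$ in $\Zp$. If $y_2' \neq y_3'$, then it has a zero or pole of odd order there. Let
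\[
  \Omega = \Zp^3 \ \text{ if } \chi^2 \neq 1, \qquad \Omega = \{ y : y_2' \not\equiv y_3' \bmod p^2 \} \ \text{ if } \chi^2 = 1.
\]
Every point of $\Omega$ is active. By compactness, there is an $s_0$ such that this is always witnessed by some $s < s_0$.

\smallskip
\emph{Choice of scales.} Fix integers $\ell \geq 1$ and $d > m$. For large $w$ we claim that there are $L' \leq e_1 < \cdots < e_\ell$ with $e_{j+1} \geq e_j + d$ and $p^{e_\ell} = o(w)$, such that $y(h, e_j) \in \Omega$ for all $j$ and all $h$ in the sum. This is clear if $\chi^2 \neq 1$.

Suppose that $\chi^2 = 1$. The integer $k' = pn_3 - n_2 = (p-1)a + 2h$ is the same for all $h \equiv \eta$, and $0 < w + 1 - k' < p$. So $\ch(k') \geq \ch(w+1) - 3$. For $y = y(h, e)$ and $e' = e + m + 1$, we have
\[
  y_3' - y_2' = \lfloor pn_3/p^{e'} \rfloor - \lfloor n_2/p^{e'} \rfloor \in \lfloor k'/p^{e'} \rfloor + \{0, 1\}.
\]
If the digits of $k'$ in positions $e'$ and $e' + 1$ differ, then $\lfloor k'/p^{e'} \rfloor \not\equiv 0, -1 \bmod p^2$, and so $y \in \Omega$. The number of such positions tends to infinity. We choose the $e_j$ using the lower half of them.

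\smallskip
\emph{Independence.} As $h$ runs through its class, $n_i$ runs through a progression whose difference has valuation at most $L'$. So $\lfloor n_i/p^{e_j} \rfloor$ is equidistributed modulo $p^d$ over any $p^{e_j + d}$ consecutive terms. Discard the $h$ for which some $\lfloor n_i/p^{e_j} \rfloor - l$ with $0 \leq l < c_i s_0$ is divisible by $p^{d - m}$. There are $O(\ell p^{-d} w)$ of them, with a constant independent of $\ell$ and $d$.

For the remaining $h$, the right side of \eqref{shift} with $e = e_j$ and $s < s_0$ depends only on $y(h, e_j)$ modulo $p^d$. So it does not change when we add multiples of $H_{e_{j+1}}$ to $h$. Adding the largest shifts first, we find that
\[
  g\Big(h + \sum_j s_j H_{e_j}\Big) = g(h) \prod_j \frac{g(h + s_j H_{e_j})}{g(h)} \qquad (0 \leq s_j \leq s_0).
\]
Each factor in the product is a non-constant function of $s_j$ with values in the image of $\chi$. Its mean therefore has absolute value at most $\vartheta$, for some $\vartheta < 1$ depending only on $\chi$.

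Shifting $h$ by $\sum_j s_j H_{e_j}$ changes the sum in the proposition by $o(w)$. Averaging over the $s_j$, we bound that sum by $(\vartheta^\ell + O(\ell p^{-d}) + o(1))w$. Let $d \to \infty$ and then $\ell \to \infty$.
\end{proof}

\section{The distribution of $a_p$}\label{final}

We first prove the theorem for the projective module $M$. Fix an even $\kappa \in \cX$, and let $\cW$ be the class of $\kappa - 1$. Let $\bT_m = \bT/(1 + p^m\cO)$, a countable discrete group. For $0 < \xi < \frac{1}{p+1}$, define a measure on $\bT_m$ by
\[
  \mu_{w, \xi} = \frac{1}{w} \sum_{v(a) < \xi w} [\langle a \rangle],
\]
where $a$ runs over the eigenvalues of $T_p$ on $\Hom_K(M, V_w)$.

\begin{theorem}\label{projective}
There is a $\Zp^*$-invariant measure $\nu$ on $\bT_m$ of mass $t_M$ such that the following hold whenever $k = w + 1$ tends to $\infty$ in $\bR$ and to $\kappa$ in $\cX$.
\begin{enumerate}
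\item For each $\xi$, we have $\mu_{w, \xi} \to \xi\nu$ in total variation after projecting to $\bT_m/\Xi$. If $\ch(k) \to \infty$, then this holds on $\bT_m$.
\item For each $\varepsilon > 0$ there are $\xi < \frac{1}{p+1}$ and a finite extension $E$ of $\Qp$ such that, for large $w$, all but $\varepsilon w$ eigenvalues of $T_p$ lie in $E$ and have slope less than $\xi w$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume that $t_M > 0$, since otherwise the spaces are $0$. By part 1 of Lemma~\ref{old}, for large $w$ we may use the eigenvalues $\alpha$ of $U$ in place of those of $T_p$ in the definition of $\mu_{w, \xi}$. Indeed, $\alpha + p^w/\alpha \in \alpha(1 + p^m\cO)$ when $v(\alpha) < \xi w$.

Let $\varepsilon > 0$ be small, and write $H = Q/2$. Call a pivot $h$ \emph{good} if $(p+1)(h + H) < w$, the pairs $(w, h)$ and $(w, h + H)$ are admissible, and $(w, h)$ is $A$-generic. By part 1 of Lemma~\ref{density}, we can choose $L$ and then $A$ so that $H > 1/\varepsilon$ and, for large $w$, at most $\varepsilon w/H$ pivots below $\frac{w}{p+1}$ fail to be good. The \emph{block} of a good pivot $h$ is the multiset of eigenvalues $\alpha$ with
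\[
  v(\gamma_h(w)) \leq v(\alpha) < v(\gamma_{h + H}(w)).
\]
By part 1 of Theorem~\ref{local}, the blocks are disjoint and each has $t_M H + O(1)$ elements. By the same result and \eqref{gamma}, there are $t_M \xi w + O(\varepsilon w)$ eigenvalues of slope less than $\xi w$. Apart from $O(\varepsilon w)$ exceptions, they are therefore the elements of the blocks with $Q' \leq h \leq \xi w$, for any fixed $Q'$.

By \eqref{gamma}, the ratio $\gamma_{h + H}(w)/\gamma_h(w)$ is a constant times a fixed number of factors $n^{\pm 1}$. For each of them, $(p-1)n$ or $p(p-1)n$ is within $pQ$ of one of the integers \eqref{three}. So for good $h$ the valuation of this ratio is bounded by a constant $C$, and for large $L'$ it depends only on $(w, h)$ modulo $Q'$. Choose $L'$ so that Theorem~\ref{periodic} also holds for this $C$.

Eventually $w \equiv \kappa - 1 \bmod Q'$. By Theorem~\ref{periodic}, for each class $\eta$ of pivots modulo $Q'$ there is a measure $\nu_\eta$ on $\bT_m$, of mass $O(H)$ and independent of $w$, with the following property. The counting measure of the block of any good $h \equiv \eta$ with $h \geq Q'$ is the translate $\gamma_h(w) \cdot \nu_\eta$. Hence, in total variation,
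\[
  \mu_{w, \xi} = \frac{1}{w} \sum_\eta \ \sum_{0 < h \leq \xi w, \ h \equiv \eta} \gamma_h(w) \cdot \nu_\eta + O(\varepsilon).
\]

Suppose that $\ch(k) \to \infty$. By Proposition~\ref{digits}, the unit parts of the $\gamma_h(w)$ in each inner sum become equidistributed in $(\bZ/p^m\bZ)^*$. Let $\nu^\varepsilon$ be the average over $\Zp^*$ of the translates of $\frac{1}{Q'}\sum_\eta \nu_\eta$. Then
\[
  \limsup \| \mu_{w, \xi} - \xi\nu^\varepsilon \| = O(\varepsilon).
\]
Without the condition on $\ch(k)$, the same holds on $\bT_m/\Xi$. Indeed, a character of $(\bZ/p^m\bZ)^*$ which is trivial on $\Xi$ has odd order.

The measure $\nu^\varepsilon$ depends neither on $\xi$ nor on the sequence of weights. Using one $\xi$ and one sequence with $\ch(k) \to \infty$, we see that the $\nu^\varepsilon$ form a Cauchy family as $\varepsilon \to 0$. Their limit $\nu$ satisfies part 1.

For part 2, we apply the count above with $M = F$. The space $\Hom_K(F, V_w)$ has dimension $\frac{tw}{p+1}$, and $t\xi w + o(w)$ of its eigenvalues have slope less than $\xi w$. So at most $t(\frac{1}{p+1} - \xi)w + o(w)$ eigenvalues on the subspace $\Hom_K(M, V_w)$ have slope at least $\xi w$. Finally, each block is stable under Galois conjugation over $\Qp$. Its elements thus have degree $O(H)$, and $\Qp$ has only finitely many extensions of bounded degree.
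\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By the Eichler-Shimura isomorphism, the eigenvalues of $T_p$ on $H^1(\Gamma_0(N), V_w)$ are those on $S_k(\Gamma_0(N))$, each taken twice, together with a bounded number of Eisenstein eigenvalues. By Proposition~\ref{resolution}, their counting measure is the alternating sum of the counting measures for $P_0, \ldots, P_n$, and it is dominated by the one for $P_0$. Also, $\dim S_k(\Gamma_0(N))/k$ tends to a positive constant.

Apply part 1 of Theorem~\ref{projective} to each $P_i$. We obtain a $\Zp^*$-invariant signed measure $\nu_{\kappa, m}$ on $\bT_m$ such that, for each $0 < \xi < \frac{1}{p+1}$, the projection to $\bT_m$ of the restriction of $\mu_k$ to $[0, \xi) \times \bT$ tends to $(p+1)\xi \, \nu_{\kappa, m}$. This holds in total variation, on $\bT_m$ if $\ch(k) \to \infty$ and on $\bT_m/\Xi$ in general. Being a limit of positive measures, $\nu_{\kappa, m}$ is positive. By part 2 of Theorem~\ref{projective} for $P_0$, it has mass $1$.

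These measures are compatible as $m$ varies. They define a $\Zp^*$-invariant probability measure $\nu_\kappa$ on $\bT = \varprojlim \bT_m$. The products of intervals with cosets of the groups $1 + p^m\cO$ determine weak convergence on $\bR \times \bT$, and similarly modulo $\Xi$. This proves both convergence statements.

Lastly, $E^*/p^{\bZ}$ is closed in $\bT$ for every finite extension $E$ of $\Qp$. By part 2 of Theorem~\ref{projective} for $P_0$, its $\nu_\kappa$-measure is as close to $1$ as we wish for suitable $E$. So $\nu_\kappa$ is concentrated on $\overline{\mathbb{Q}}_p^*/p^{\bZ}$.
\end{proof}

\begin{thebibliography}{LWX17}

\bibitem[BBL26]{BBL26} C. Bao, J. Bergdall and B. Levin. On the distribution of modular points on deformation spaces. arXiv:2612.50741.

\bibitem[BP19]{BP19} J. Bergdall and R. Pollack. Slopes of modular forms and the ghost conjecture. \emph{Int. Math. Res. Not.} (2019).

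\bibitem[BGR18]{BGR18} S. Bhattacharya, E. Ghate and S. Rozensztajn. Reductions of Galois representations of slope $1$. \emph{J. Algebra} 508 (2018).

\bibitem[Bru66]{Bru66} A. Brumer. Pseudocompact algebras, profinite groups and class formations. \emph{J. Algebra} 4 (1966).

\bibitem[BC05]{BC05} K. Buzzard and F. Calegari. Slopes of overconvergent $2$-adic modular forms. \emph{Compos. Math.} 141 (2005).

\bibitem[BG16]{BG16} K. Buzzard and T. Gee. Slopes of modular forms. arXiv:1502.02518.

\bibitem[Col97]{Col97} R. Coleman. $p$-adic Banach spaces and families of modular forms. \emph{Invent. Math.} 127 (1997).

\bibitem[CDF97]{CDF97} J. B. Conrey, W. Duke and D. W. Farmer. The distribution of the eigenvalues of Hecke operators. \emph{Acta Arith.} 78 (1997).

\bibitem[Eme06]{Eme06} M. Emerton. On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms. \emph{Invent. Math.} 164 (2006).

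\bibitem[EP10]{EP10} M. Emerton and V. Pa\v{s}k\=unas. On the effaceability of certain $\delta$-functors. \emph{Ast\'erisque} 331 (2010).

\bibitem[Gou01]{Gou01} F. Q. Gouv\^ea. Where the slopes are. \emph{J. Ramanujan Math. Soc.} 16 (2001).

\bibitem[Laz65]{Laz65} M. Lazard. Groupes analytiques $p$-adiques. \emph{Publ. Math. IH\'ES} 26 (1965).

\bibitem[LTXZ]{LTXZ} R. Liu, N. X. Truong, L. Xiao and B. Zhao. Slopes of modular forms and geometry of eigencurves. arXiv:2302.07697.

\bibitem[LWX17]{LWX17} R. Liu, D. Wan and L. Xiao. The eigencurve over the boundary of weight space. \emph{Duke Math. J.} 166 (2017).

\bibitem[Pas10]{Pas10} V. Pa\v{s}k\=unas. Admissible unitary completions of locally $\Qp$-rational representations of $\GL_2(F)$. \emph{Represent. Theory} 14 (2010).

\bibitem[Ser62]{Ser62} J.-P. Serre. Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques. \emph{Publ. Math. IH\'ES} 12 (1962).

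\bibitem[Ser65]{Ser65} J.-P. Serre. Sur la dimension cohomologique des groupes profinis. \emph{Topology} 3 (1965).

\bibitem[Ser97]{Ser97} J.-P. Serre. R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$. \emph{J. Amer. Math. Soc.} 10 (1997).

\bibitem[Sob18]{Sob18} B. Sobolewski. On the last nonzero digits of $n!$ in a given base. arXiv:1809.06947.

\bibitem[Wan26]{Wan26} L. Wang. The local and global ghost theorems in the non-generic case. arXiv:2609.16714.

\end{thebibliography}

\end{document}
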